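# Minimax Estimation of Spectral Functionals of Large Covariance Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the estimation of $\operatorname{tr}\{f(\Sigma)B\}$ from $n$ independent $\mathcal N(0,\Sigma)$ vectors in $\mathbb R^d$, where $f$ has Hölder smoothness $s$ and $B$ is known. We determine the minimax risk for all $n$, $d$ and $B$, up to constants depending only on $s$. It is $\|B\|_F/\sqrt n+\|B\|_*h^s$, where $h$ is of order $\sqrt{d/n}/\log d$ when $d\le n$ and of order $\log(ed/n)/\log d$ when $d>n$. The upper bound uses extrapolation of growing order over subsamples. The lower bound uses a Haar frame whose columns are analyzed one at a time. For bilinear forms and $d=n^\alpha$, root-$n$ estimation is possible if and only if $s\ge1/(1-\alpha)$. We also show that $h$ is the minimax rate for the eigenvalues of $\Sigma$, and the critical eigengap for estimating an entry of a spectral projector.

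## 1 Introduction

Much of multivariate analysis depends on a covariance matrix through a function of its eigenvalues. Whitening, ridge regularization and principal components are all of this kind. Often only one number is needed, such as an entry of $f(\Sigma)$ or its trace. In high dimensions the plug-in estimate of that number fluctuates little but is badly biased. Two questions follow. How smooth must $f$ be for the bias to be removable, and what accuracy is attainable when it is not?

We answer both for Gaussian data. One scale $h$ governs the problem: the data determine the spectrum down to resolution $h$ and no further. When $d\le n$, this scale is smaller by a factor $\log d$ than the operator-norm error $\sqrt{d/n}$ of the sample covariance matrix.

Our starting point is an idea of Bordino, Berrett and Klopp (2026), developed for bilinear forms of incomplete low-rank panels. They show that, conditionally on a reduced block, the error of their subspace estimate is carried by a Haar-distributed frame. A fixed projection therefore sees only a small share of it. We build these two properties into a prior and obtain a lower bound. Conditional uniformity lets us hide a constant fraction of the eigenvalues. Compression by the frame forces every fixed bilinear form to track their average.

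**Related work.** Koltchinskii (2021) constructed efficient estimators of $\operatorname{tr}\{f(\Sigma)B\}$ for $\|B\|_*\le1$ when $d\le n^\alpha$ and $s>1/(1-\alpha)$. The rate $n^{-1/2}+(d/n)^{s/2}$ was later obtained for general smooth functionals (Koltchinskii and Zhilova, 2021; Koltchinskii, 2022), and traces are treated by Koltchinskii (2024). Over the class of *all* smooth functionals this rate is optimal, by constructions going back to Nemirovski (2000). The hard functionals there are built from packings and do not have the form $\operatorname{tr}\{f(\Sigma)B\}$. To our knowledge, the minimax rate for this form and the necessity of the threshold $1/(1-\alpha)$ have remained open. We show that the exponent is right, and that the rate can be improved by a factor $(\log d)^s$.

For the eigenvalues themselves, El Karoui (2008) and Ledoit and Wolf (2015) gave consistent estimators when $n\asymp d$. Kong and Valiant (2017) obtained finite-sample bounds that also allow $n\ll d$. Their bound for $k$ moments carries a factor $k^{O(k)}$, which gives error $\log\log d/\log d$ when $n\asymp d$. We know of no matching lower bound. For functionals of eigenvectors, Koltchinskii, Löffler and Nickl (2020) require an eigengap exceeding the operator-norm error. Li, Cai, Poor and Chen (2025) allow smaller gaps between the spikes of a low-rank model.

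Several of our tools are established. Polynomial approximation and its dual, moment matching, come from Lepski, Nemirovski and Spokoiny (1999) and Cai and Low (2011). Han, Jiao and Weissman (2018) applied them to sorted probability vectors. The closest work on matrices is that of Thépaut and Verzelen (2024), who use these tools with rotation-invariant priors for Schatten norms and singular values under additive Gaussian noise. Extrapolation of fixed order over subsamples is used by Jiao and Han (2020) and Koltchinskii (2022). Operator Bernstein inequalities are surveyed by Aleksandrov and Peller (2016), and the one-spike likelihood calculation is familiar from Onatski, Moreira and Hallin (2013).

**Notation.** The operator, Frobenius and nuclear norms are $\|\cdot\|_{\rm op}$, $\|\cdot\|_F$ and $\|\cdot\|_*$, and $\langle A,B\rangle=\operatorname{tr}(AB)$ for symmetric matrices. The derivative of $A\mapsto g(A)$ is $Dg(A)$. We write $\|\xi\|_{L^2}=(\mathbb E\xi^2)^{1/2}$, and $\operatorname{sd}$ for standard deviation. The error of best uniform approximation of $\varphi$ on $K$ by polynomials of degree at most $L$ is $E_L(\varphi;K)$. Constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, depend only on $s$.

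## 2 Estimation of spectral functionals

### 2.1 Statistical setting and main result

We observe independent $X_1,\dots,X_n\sim\mathcal N(0,\Sigma)$, with $\Sigma$ in $\mathcal S_d:=\{\Sigma:0\preceq\Sigma\preceq I_d\}$. For a fixed symmetric $B\neq0$, the target is
$$\mu_f(\Sigma):=\langle f(\Sigma),B\rangle .$$
For unit vectors $x,y$, the choice $B=(xy^\top+yx^\top)/2$ gives $x^\top f(\Sigma)y$, and has $\|B\|_*=1$ and $\|B\|_F\asymp1$. The choice $B=I_d$ gives $\operatorname{tr}f(\Sigma)$.

Write $s=j+\beta$, with $j\ge0$ an integer and $\beta\in(0,1]$. The class $\mathcal F_s$ consists of the functions supported in $[-1,2]$ whose derivatives of orders $0,\dots,j$ are bounded by one, and whose $j$th derivative is $\beta$-Hölder with constant one. Put $\delta:=\sqrt{d/n}$ and
$$
h=h(n,d):=\begin{cases}\delta/\log(ed),&d\le n,\\[2pt] \log(ed/n)/\log(ed),&d>n,\end{cases}
\qquad
\Upsilon:=\frac{\|B\|_F}{\sqrt n}+\|B\|_*\,h^s .
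$$
In both cases $1/(2\sqrt n)\le h\le\min(1,\delta)$. Theorems 1 and 2 below show that, for every $s>0$, $n$, $d$ and $B$,
$$
\sup_{f\in\mathcal F_s}\ \inf_{T}\ \sup_{\Sigma\in\mathcal S_d}\|T-\mu_f(\Sigma)\|_{L^2}\asymp\Upsilon ,\tag{1}
$$
where the infimum is over all estimators.

### 2.2 Proposed methodology

Let $\hat\Sigma_{i,m}$ be the uncentered sample covariance matrix of the $m$ observations starting at $X_i$, with indices read cyclically. Write $\hat\Sigma_m:=\hat\Sigma_{1,m}$ and $\hat\Sigma:=\hat\Sigma_n$. Each Taylor term in the bias of $g(\hat\Sigma_m)$ is a polynomial in $1/m$, which suggests extrapolating to $1/m=0$. For $1\le k\le n/2$ and $j=0,\dots,k$, set
$$
m_j:=n-j\Big\lfloor\frac n{2k}\Big\rfloor,\qquad w_j:=\prod_{i\ne j}\frac{m_j}{m_j-m_i},\qquad 
J_k[g]:=\sum_{j=0}^k\frac{w_j}{n}\sum_{i=1}^n\langle g(\hat\Sigma_{i,m_j}),B\rangle .
$$
Fix an even Schwartz function $\mathsf K$ whose Fourier transform is supported in $[-1,1]$ and equals one near zero. Let $S_tf$ be the convolution of $f$ with $t\mathsf K(t\,\cdot)$, so that $S_tf$ has no frequencies above $t$.

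Extrapolation of order $k$ controls the bias at frequencies up to a multiple of $k/\delta$, and inflates the standard deviation by $e^{O(k)}$. A fixed bilinear form of $\hat\Sigma-\Sigma$ is smaller than $\delta$ by a factor $\sqrt d$, so we can afford $k\asymp\log d$. Low frequencies are handled at a fixed order, which preserves efficiency.

**Algorithm 1.** The constants $C_1$ and $\kappa$ are specified in Lemma S5 and Section S1.1. The integer $n_0=n_0(s)$ is large enough that $2L\le n$ in Step 2.

1. If $n<n_0$, return $\hat\mu=0$.
2. If $d\le n$, set $k_0=\lceil s\rceil$, $L=\max\{k_0,\lceil\log(ed)/40\rceil\}$, $t=L/(C_1\delta)$ and $t_0=t/L^{s+1}$. Return
$$\hat\mu=J_{k_0}[S_{t_0}f]+J_L[S_tf-S_{t_0}f].$$
3. If $d>n$, set $L=\lfloor\kappa/h\rfloor$. Return $\hat\mu=0$ if $L=0$. Otherwise return $\hat\mu=J_L[p]$, where $p$ is the best uniform approximation of $f$ on $[0,1]$ of degree at most $L$.

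The procedure uses $O(n\log(ed))$ eigendecompositions.

## 3 Theoretical analysis

### 3.1 Upper bound

**Theorem 1.** *For all $f\in\mathcal F_s$ and $\Sigma\in\mathcal S_d$, the output of Algorithm 1 satisfies*
$$\|\hat\mu-\mu_f(\Sigma)\|_{L^2}\le C\Upsilon .$$
*Suppose further that $s>1$ and $d\le n$, and put $G:=Df(\Sigma)[B]$ and $\gamma:=\min(s-1,1)/2$. Then*
$$
\big\|\hat\mu-\mu_f(\Sigma)-\langle G,\hat\Sigma-\Sigma\rangle\big\|_{L^2}\le C\Big(\|B\|_*h^s+\delta^\gamma\frac{\|B\|_F}{\sqrt n}\Big).\tag{2}
$$

The linear term in (2) has variance $v^2/n$, where $v^2=2\|\Sigma^{1/2}G\Sigma^{1/2}\|_F^2$. This is the efficient variance identified by Koltchinskii (2021). Suppose that $s>1$, $v\gtrsim\|B\|_F$ and $\|B\|_*h^s=o(\|B\|_F/\sqrt n)$. Then $\delta\to0$, and Lyapunov's theorem gives $\sqrt n\{\hat\mu-\mu_f(\Sigma)\}/v\to\mathcal N(0,1)$ in distribution.

### 3.2 Discussion of the assumptions

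The bound $\Sigma\preceq I_d$ fixes the scale, and no lower bound on the eigenvalues is needed. The support condition on $f$ is harmless, since only its values on $[0,1]$ enter the target.

The dimension enters the proof of Theorem 1 only through the moment inequality (A1) of Section S3. The theorem therefore holds in any ambient dimension if $d$ is taken to be an integer upper bound on $\operatorname{tr}\Sigma$. Gaussianity is used through (A1), the Poincaré inequality and the formula for $v^2$. We have not optimized the constants.

### 3.3 Minimax lower bound

One function attains the worst case for all $n$, $d$ and $B$. Let $\psi_s(x):=(x-\tfrac12)_+^s$. On $[0,1]$ it agrees with a constant multiple of a member of $\mathcal F_s$.

**Theorem 2.** *For every estimator $T$ there is a $\Sigma$ with spectrum in $[1/4,1]$ such that*
$$\mathbb P_\Sigma\big\{|T-\mu_{\psi_s}(\Sigma)|\ge c\Upsilon\big\}\ge1/4 .$$

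Our two priors perturb a multiple of the identity along a Haar frame with a number of columns proportional to $d$. We compare them by changing one eigenvalue at a time. Given all the other columns, the remaining one is uniform in a space of dimension at least $d/4$. Each comparison thus reduces to a one-spike problem that can be computed exactly.

Theorems 1 and 2 prove (1). Comparing the two terms of $\Upsilon$ gives the following.

**Corollary 3.** *Let $n\to\infty$.*

*(i) For $s>1$ and a bilinear form in unit vectors, the risk (1) is $O(n^{-1/2})$ if and only if $d=O(n^{1-1/s}\log^2n)$.*

*(ii) Let $d\asymp n^\alpha$ with $0<\alpha<1$. The risk (1) is $O(\|B\|_F/\sqrt n)$ for bilinear forms if and only if $s\ge1/(1-\alpha)$, and for traces if and only if $s\ge(1+\alpha)/(1-\alpha)$.*

Because of the logarithm in $h$, the efficiency statement after Theorem 1 also applies at the boundary values of $s$ in (ii).

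## 4 Eigenvalues and spectral projectors

### 4.1 Estimation of the spectrum

Let $\lambda_1(\Sigma)\ge\dots\ge\lambda_d(\Sigma)$ be the eigenvalues of $\Sigma$.

**Theorem 4.** *For all $n$ and $d$, with absolute constants,*
$$
\inf_{\hat\lambda}\ \sup_{\Sigma\in\mathcal S_d}\ \mathbb E\,\frac1d\sum_{i=1}^d|\hat\lambda_i-\lambda_i(\Sigma)|\asymp h .
$$

Accuracy $\varepsilon\lesssim1/\log d$ therefore takes order $d/(\varepsilon\log d)^2$ observations. For larger $\varepsilon$, up to a small constant, it takes $d^{1-\Theta(\varepsilon)}$. When $d\le n$, the sample eigenvalues have error of order $\sqrt{d/n}$ at $\Sigma=I_d$, so they lose a factor $\log d$.

### 4.2 The critical eigengap

For $0<g\le1/2$, let $\mathcal S_d(g)$ contain the matrices in $\mathcal S_d$ with no eigenvalue in $(\frac12-g,\frac12+g)$. Let $P(\Sigma)$ project onto the eigenvectors with eigenvalue above $1/2$. Its rank is unrestricted.

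**Theorem 5.** *There are absolute constants $c,C,d_0>0$ such that the following hold for all unit vectors $x,y$.*

*(i) Some estimator satisfies $\|T-x^\top P(\Sigma)y\|_{L^2}\le Ch/g$ throughout $\mathcal S_d(g)$.*

*(ii) If $d\ge d_0$ and $g\le ch$, every estimator satisfies $\mathbb P_\Sigma\{|T-x^\top P(\Sigma)y|\ge1/72\}\ge1/4$ for some $\Sigma\in\mathcal S_d(g)$.*

An entry of the projector can thus be estimated consistently at gaps well below $\sqrt{d/n}$, the scale required by the Davis–Kahan bound. The gain is exactly of order $\log d$ when $d\le n$.

# Supplementary Material

Section S1 proves the theorems. It relies on the lemmas of Section S2 and on the standard facts (A1)–(A5) recorded in Section S3.

## S1 Proofs

### S1.1 Proofs for Section 3.1

*Proof of Theorem 1.* Whenever the algorithm returns zero, $h\ge c$. Both claims then follow from $|\mu_f(\Sigma)|\le\|B\|_*$ and, for $s>1$, from $v^2\le2\|B\|_F^2$. We exclude these cases.

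**The case $d\le n$.** Here $L\asymp\log(ed)$, $1/t\asymp h$ and $22^L\lesssim d^{1/12}$. Write $b_k(u):=\mathbb EJ_k[S_uf]-\mu_{S_uf}(\Sigma)$. Then
$$
\mathbb E\hat\mu-\mu_f(\Sigma)=\mu_{S_tf-f}(\Sigma)+b_{k_0}(t_0)+b_L(t)-b_L(t_0).
$$
We have $C_1t\delta=L$ and $C_1t_0\delta=L^{-s}$. By (A4) and Lemma S5, the four terms are at most $C\|B\|_*$ times
$$
t^{-s},\qquad t_0^{-s}L^{-s(k_0+1)},\qquad t^{-s},\qquad t_0^{-s}(t_0/t)^{L+1},
$$
respectively. Each is at most $t^{-s}$, because $L\ge k_0\ge s$ and $t_0=t/L^{s+1}$. The bias is therefore at most $C\|B\|_*h^s$.

For the variance, Lemma S3, (A1) and (A2) give
$$\operatorname{sd}J_k[g]\lesssim22^k\|g'\|_\infty\|B\|_F/\sqrt n .$$
By (A4), $\|(S_tf-S_{t_0}f)'\|_\infty\lesssim t^{1-s}+t_0^{1-s}$. Since $t/\sqrt n=L/(C_1\sqrt d)$,
$$
\frac{22^L(t^{1-s}+t_0^{1-s})}{\sqrt n}\lesssim t^{-s}\,d^{1/12-1/2}L^{s^2+1}\lesssim h^s.\tag{S1}
$$
The second term of $\hat\mu$ thus has standard deviation at most $C\|B\|_Fh^s$. If $s\le1$, so does the first, because $\|(S_{t_0}f)'\|_\infty\lesssim t_0^{1-s}$. This finishes the case $s\le1$.

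If $s>1$, Lemma S4(ii), (A2) and (A4) give
$$
\|D(S_{t_0}f)(\hat\Sigma_m)[B]-G\|_F\lesssim\|B\|_F\big(\|\hat\Sigma_m-\Sigma\|_{\rm op}^\gamma+t_0^{1-s}\big).
$$
Lemma S3 with $G_0=G$, together with (A1) and (S1), yields
$$
\operatorname{sd}\big(J_{k_0}[S_{t_0}f]-\langle G,\hat\Sigma\rangle\big)\lesssim\|B\|_F\big(\delta^\gamma/\sqrt n+h^s\big).
$$
This proves (2). The first claim follows since $v^2\le2\|B\|_F^2$.

**The case $d>n$.** We will choose $\kappa\le1/8$. As $L\ge1$, we have $h\le1/2$, and hence $n\ge(ed)^{1/2}$. Also $L\le\kappa\log(ed)$, so $2L\le n$.

By Lemma S2, $J_L[p]$ is unbiased for $\mu_p(\Sigma)$. By (A5), the bias of $\hat\mu$ is at most $C\|B\|_*L^{-s}\lesssim\|B\|_*h^s$, and
$$
|\hat\mu-\mathbb E\hat\mu|\le C\,W,\qquad W:=C_2^L\sum_{\ell=1}^L\big|J_L[x^\ell]-\mathbb EJ_L[x^\ell]\big| .\tag{S2}
$$
For $1\le q\le2L$ and $m\ge n/2$, (A1) bounds $(\mathbb E\|\hat\Sigma_m\|_{\rm op}^q)^{1/q}$ by an absolute multiple of $d/n$. Lemma S3 and (A2) then give
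$$\|W\|_{L^2}\le(ed/n)^{AL}\,\|B\|_F/\sqrt n$$
for an absolute constant $A\ge1$. Take $\kappa=1/(8A)$, so that $(ed/n)^{AL}\le(ed)^{1/8}$. Then $\|W\|_{L^2}\le(ed)^{-1/8}\|B\|_F\lesssim h^s\|B\|_F$, since $h\ge1/\log(ed)$. ∎

### S1.2 Proofs for Section 3.3

Define
$$
a:=\tfrac18\min(1,\delta),\qquad L_*:=\Big\lceil\frac{4\log(ed)}{\log\{e\max(1,d/n)\}}\Big\rceil .
$$
Then $L_*\le5\log(ed)$ and $a/L_*\ge h/40$. The next proposition turns any failure of polynomial approximation into a statistical lower bound.

**Proposition S1.** *Assume $L_*\le n$. Let $\lambda\in[1/3,2/3]$, and let $K\subseteq[-1,1]$ be compact with $0\in K$. Suppose that $\varphi(\theta):=f(\lambda(1+a\theta))$ is continuous on $K$, with $\varphi(0)=0$ and $0\le\varphi\le M$. If*
$$E:=E_{L_*}(\varphi;K)\ge102M/\sqrt d>0,$$
*then for every estimator $T$ there is a $\Sigma$ with spectrum in $\lambda(1+aK)$ such that*
$$\mathbb P_\Sigma\{|T-\mu_f(\Sigma)|\ge E\|B\|_*/18\}\ge1/4.$$

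*Proof.* Since $E\le M$, the hypothesis forces $d\ge102^2$.

**The priors.** By the Hahn–Banach and Riesz theorems, some signed measure $\nu$ on $K$ has total variation one, annihilates polynomials of degree at most $L_*$, and satisfies $\int\varphi\,d\nu=E$. The probability measures $\pi_1=2\nu_+$ and $\pi_0=2\nu_-$ have the same first $L_*$ moments, and $\int\varphi\,d(\pi_1-\pi_0)=2E$.

Split the eigenvalues of $B$ into the nonnegative and the negative ones. Let $\beta_1$ be the sum over the more numerous group and $\beta_2$ the sum over the other. Then
$$\|B\|_*=|\beta_1|+|\beta_2|\le2|\beta_1|+|\beta_1+\beta_2|.$$
Hence there is a subspace $\mathcal H$ of dimension $p\ge d/2$ on which the compression $B_{\mathcal H}$ satisfies $|\operatorname{tr}B_{\mathcal H}|\ge\|B\|_*/3$. It is either the eigenspace of the more numerous group or $\mathbb R^d$.

Let $R=\lfloor p/2\rfloor$, and let $(o_1,\dots,o_R)$ be a Haar orthonormal frame in $\mathcal H$. Under prior $\iota\in\{0,1\}$, draw $\theta_1,\dots,\theta_R$ independently from $\pi_\iota$, independently of the frame, and set
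$$
\Sigma=\lambda\Big(I_d+a\sum_{j=1}^R\theta_jo_jo_j^\top\Big).
$$
Its spectrum lies in $\lambda(1+aK)$.

**Conditional uniformity.** Let $\mathbb P^{(j)}$ be the law of the data when $\theta_1,\dots,\theta_j$ are drawn from $\pi_1$ and the others from $\pi_0$. To compare $\mathbb P^{(j-1)}$ with $\mathbb P^{(j)}$, condition on $(\theta_i,o_i)_{i\ne j}$, which has the same law under both.

Given these variables, $o_j$ is uniform on the unit sphere of $\mathcal H_j:=\mathcal H\cap\{o_i:i\ne j\}^\perp$. This space has dimension $p-R+1\ge d/4$ and is invariant under $\Sigma$. The projections of the data onto $\mathcal H_j$ and $\mathcal H_j^\perp$ are therefore independent, and the law of the second does not involve $(\theta_j,o_j)$. After scaling by $\lambda^{-1/2}$, the first is the experiment of Lemma S6. By convexity of total variation and the triangle inequality,
$$
\operatorname{TV}(\mathbb P^{(0)},\mathbb P^{(R)})\le R\,(ed)^{-2}\le1/14 .
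$$

**Compression.** Put $y_j=o_j^\top Bo_j$, so that $\mu_f(\Sigma)=\sum_{j\le R}\varphi(\theta_j)y_j$. The second and fourth moments of a uniform unit vector give
$$\mathbb Ey_j=\operatorname{tr}B_{\mathcal H}/p,\qquad \operatorname{Var}y_j\le2\|B\|_F^2/p^2 .$$
Complete the frame to a Haar basis of $\mathcal H$. Then $y_1,\dots,y_p$ are exchangeable with constant sum, so their covariances are nonpositive. Conditioning on the $\theta_j$ and using $0\le\varphi\le M$, we obtain under either prior
$$
\operatorname{Var}\mu_f(\Sigma)\le RM^2\,\frac{2\|B\|_F^2+\|B\|_*^2}{p^2}\le\frac{4M^2\|B\|_*^2}{d}.
$$
Let $r=E\|B\|_*/18$. The two prior means differ by $2E(R/p)|\operatorname{tr}B_{\mathcal H}|\ge4r$. By Chebyshev's inequality, $\mu_f(\Sigma)$ is farther than $r$ from its prior mean with probability at most $1/8$.

**Conclusion.** Consider the test that selects the prior whose mean is nearer to $T$. Its two error probabilities sum to at least $13/14$. It is correct whenever $|T-\mu_f(\Sigma)|<r$ and $\mu_f(\Sigma)$ is within $r$ of its prior mean. The probabilities of $|T-\mu_f(\Sigma)|\ge r$ under the two priors therefore sum to at least $13/14-1/4>1/2$. One of them exceeds $1/4$, and so does the probability at some $\Sigma$ in the support of that prior. ∎

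*Proof of Theorem 2.* It suffices to treat the two terms of $\Upsilon$ separately. We twice use Le Cam's bound: two parameters whose laws have Kullback–Leibler divergence at most $1/32$ force an error of half their separation with probability at least $1/4$.

For the first term, compare $\frac34I_d$ with $\frac34I_d+\varepsilon B/\|B\|_F$, where $\varepsilon=1/(8\sqrt n)$. The divergence is at most $\frac n2(\frac43\varepsilon)^2=1/72$. Both matrices commute with $B$ and have spectrum in $[5/8,7/8]$, where $\psi_s'\ge c$. Their functionals thus differ by at least $c\varepsilon\|B\|_F$.

For the second term, first let $d\ge d_0(s)$ and $n\ge\sqrt d$. For $d_0$ large, $L_*\le n$. Apply Proposition S1 with $\lambda=1/2$, $K=[-1,1]$ and $\varphi(\theta)=M\theta_+^s$, where $M=(a/2)^s$. Lemma S7 gives $E\ge cML_*^{-s}$. This exceeds $102M/\sqrt d$ for $d_0$ large, and it is at least $ch^s$, as required.

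If $d\ge d_0$ and $n<\sqrt d$, use the bound for $n'=\lceil\sqrt d\rceil$ observations. Additional data can be ignored, and $h(n',d)\ge1/3\ge h(n,d)/3$.

If $d<d_0$, let $u$ be a unit eigenvector of $B$ with $|u^\top Bu|=\|B\|_{\rm op}$. Compare $I_d/2$ with $I_d/2+uu^\top/(8\sqrt n)$. The divergence is at most $1/32$. The functionals differ by $\|B\|_{\rm op}(8\sqrt n)^{-s}\gtrsim\|B\|_*h^s$, since $h\le\sqrt{d_0/n}$. ∎

### S1.3 Proofs for Section 4

*Proof of Theorem 4.* Take $s=1$ and $B=I_d/d$. The function $\psi_1$ is 1-Lipschitz, so the lower bound follows from Theorem 2.

Let $\mathcal L$ be the 1-Lipschitz functions on $[0,1]$ vanishing at zero. Extend each to a member of $\mathcal F_1$, by zero on the negative axis and linearly on $[1,2]$. Let $T(f)=J_L[S_tf]$ when Step 2 of Algorithm 1 applies, and let $T(f)$ be the output of the algorithm otherwise. We claim that
$$Z:=\sup_{f\in\mathcal L}|T(f)-\mu_f(\Sigma)|\quad\text{satisfies}\quad\mathbb EZ\lesssim h.$$
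The bias bounds in Section S1.1 are uniform in $f$. For $d>n$, the variable $W$ in (S2) does not depend on $f$, which proves the claim in that case.

For $d\le n$, the functions $S_tf$ are $C$-Lipschitz. Let $\hat\Sigma_m'$ be an independent copy of $\hat\Sigma_m$. Symmetrization bounds $\mathbb E\sup_f|T(f)-\mathbb ET(f)|$ by
$$
C\,22^L\max_{n/2\le m\le n}\ \frac1d\sum_{i=1}^d\mathbb E|\lambda_i(\hat\Sigma_m)-\lambda_i(\hat\Sigma_m')| .
$$
Each $\lambda_i(\hat\Sigma_m)^{1/2}$ is an $m^{-1/2}$-Lipschitz function of the underlying standard Gaussian matrix. The Poincaré inequality, Cauchy–Schwarz and (A1) bound each expectation by $C/\sqrt n$. The display is thus at most $Cd^{1/12}\delta/\sqrt d\lesssim h$.

Now choose $\hat\lambda$ to minimize $\sup_{f\in\mathcal L}|d^{-1}\sum_if(\hat\lambda_i)-T(f)|$ among nonincreasing vectors with entries in $h\mathbb Z\cap[0,1]$. Rounding the true eigenvalues shows that the minimum is at most $Z+h$. By Kantorovich duality,
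$$
\frac1d\sum_i|\hat\lambda_i-\lambda_i(\Sigma)|=\sup_{f\in\mathcal L}\Big|\frac1d\sum_if(\hat\lambda_i)-\mu_f(\Sigma)\Big|\le2Z+h .\qquad∎
$$

*Proof of Theorem 5.* Take $B=(xy^\top+yx^\top)/2$.

For (i), let $f$ equal zero below $\frac12-g$, equal one above $\frac12+g$, and be linear in between. Then $f(\Sigma)=P(\Sigma)$ on $\mathcal S_d(g)$, and $gf$ agrees on $[0,1]$ with a member of $\mathcal F_1$. Apply Theorem 1 with $s=1$, and use $n^{-1/2}\le2h$.

For (ii), we may assume $n\ge\sqrt d$, as in the proof of Theorem 2. Put
$$\eta=\frac1{40L_*},\qquad K=[-1,1]\setminus(\tfrac12-\eta,\tfrac12+\eta),\qquad\lambda=\frac1{2+a}.$$
The set $\lambda(1+aK)$ avoids the open interval of radius $\lambda a\eta\ge ch$ about $1/2$. For $f=\mathbf 1_{(1/2,\infty)}$ we have $\varphi=\mathbf 1_{(1/2,1]}$ on $K$.

Suppose that a polynomial $p$ of degree at most $L_*$ is within $1/4$ of $\varphi$ on $K$, and let $\bar p=\max_{[-1,1]}|p|$. By (A3), $|p'|\le2L_*\bar p$ on $[-3/4,3/4]$. Hence $\bar p\le5/4+\bar p/20$, so $\bar p<2$. The increment of $p$ across the removed interval is then at most $4\eta L_*\bar p<1/5$, whereas it must be at least $1/2$. This contradiction shows that $E_{L_*}(\varphi;K)\ge1/4$. Proposition S1 with $M=1$ completes the proof. ∎

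## S2 Extrapolation, smoothing and the one-spike experiment

**Lemma S2.** *For $1\le k\le n/2$, the sizes $m_j$ lie in $[n/2,n]$, and*
$$\sum_jw_j=1,\qquad\sum_j|w_j|\le22^k.$$
*For $1\le\ell\le k$ and every $\ell$-linear form $\Phi$,*
$$\sum_jw_j\,\mathbb E\,\Phi(\hat\Sigma_{m_j}-\Sigma,\dots,\hat\Sigma_{m_j}-\Sigma)=0 .$$
*In particular, $J_k[p]$ is unbiased for $\mu_p(\Sigma)$ when $p$ is a polynomial of degree at most $k$.*

*Proof.* The $w_j$ are the Lagrange weights for evaluating at zero a polynomial of degree at most $k$ from its values at the points $1/m_j$. In particular they sum to one. Since $\lfloor n/(2k)\rfloor\ge n/(4k)$,
$$\sum_j|w_j|\le\sum_j\frac{(4k)^k}{j!\,(k-j)!}=\frac{(8k)^k}{k!}\le22^k .$$
Expand $\hat\Sigma_m-\Sigma$ as an average of independent centered matrices, and group the index tuples in $\mathbb E\Phi$ by their pattern of coincidences. A pattern containing a singleton contributes zero. Any other pattern has $b\le\ell/2$ blocks and contributes a constant times $m^{-\ell}m(m-1)\cdots(m-b+1)$. This is a polynomial in $1/m$ of degree less than $\ell$ that vanishes at zero, so the weights annihilate it. The last claim follows by expanding $p(\hat\Sigma_m)$ about $\Sigma$. ∎

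**Lemma S3.** *Let $g$ be continuously differentiable, with derivative of polynomial growth, and let $G_0$ be a deterministic symmetric matrix. Then*
$$
\operatorname{sd}\big(J_k[g]-\langle G_0,\hat\Sigma\rangle\big)\le22^k\max_{n/2\le m\le n}\Big\{\frac4m\,\mathbb E\,\|\hat\Sigma_m\|_{\rm op}\,\|Dg(\hat\Sigma_m)[B]-G_0\|_F^2\Big\}^{1/2}.
$$

*Proof.* We have $n^{-1}\sum_i\hat\Sigma_{i,m}=\hat\Sigma$ and $\sum_jw_j=1$. By Minkowski's inequality it suffices to treat $\langle g(\hat\Sigma_m),B\rangle-\langle G_0,\hat\Sigma_m\rangle$. Write $\hat\Sigma_m=\Sigma^{1/2}Z^\top Z\Sigma^{1/2}/m$ with $Z$ standard Gaussian. The gradient in $Z$ is
$$\frac2m\,Z\Sigma^{1/2}\{Dg(\hat\Sigma_m)[B]-G_0\}\Sigma^{1/2}.$$
The Gaussian Poincaré inequality gives the result. ∎

**Lemma S4.** *Let $f\in\mathcal F_s$ and $u>0$, and let $A,H$ be symmetric.*

*(i) For every integer $k\ge s$ and real $z$,*
$$\Big\|\frac{d^{k+1}}{dz^{k+1}}(S_uf)(A+zH)\Big\|_{\rm op}\le Cu^{k+1-s}\|H\|_{\rm op}^{k+1},$$
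*with $C$ independent of $k$.*

*(ii) If $s>1$, then $\|D(S_uf)(A+H)[B]-D(S_uf)(A)[B]\|_F\le C\|H\|_{\rm op}^\gamma\|B\|_F$.*

*Proof.* Write $S_uf=\sum_\tau g_\tau$, where $g_\tau=S_\tau f-S_{\tau/2}f$ and $\tau$ ranges over $u,u/2,u/4,\dots$. The function $g_\tau$ has a bounded Fourier transform supported in $[-\tau,\tau]$. By (A4), $\|g_\tau\|_\infty\lesssim\min(1,\tau^{-s})$, and by (A3), $\|g_\tau'\|_\infty\le\tau\|g_\tau\|_\infty$.

For real $\xi$ and complex $z$,
$$\|e^{i\xi(A+zH)}\|_{\rm op}\le\exp(|\xi|\,|\operatorname{Im}z|\,\|H\|_{\rm op}).$$
Fourier inversion and Duhamel's formula therefore show that $z\mapsto g_\tau(A+zH)$ and $z\mapsto Dg_\tau(A+zH)[B]$ are entire, of exponential type at most $\tau\|H\|_{\rm op}$. On the real axis, the first is bounded by $\|g_\tau\|_\infty$ in operator norm. By (A2), the second is bounded by $\|g_\tau'\|_\infty\|B\|_F$ in Frobenius norm.

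Apply (A3) to linear functionals of these maps. The contribution of $g_\tau$ to (i) is at most $C\tau^{k+1-s}\|H\|_{\rm op}^{k+1}$, and these terms decrease at least geometrically with ratio $1/2$. Its contribution to (ii) is at most
$$
\min(2,\tau\|H\|_{\rm op})\,\|g_\tau'\|_\infty\|B\|_F\lesssim\|H\|_{\rm op}^\gamma\,\tau^{1+\gamma}\min(1,\tau^{-s})\,\|B\|_F .
$$
These terms have a sum bounded uniformly in $u$, because $1+\gamma<s$. ∎

**Lemma S5.** *There is a constant $C_1=C_1(s)$ such that, for $f\in\mathcal F_s$, $u>0$, $d\le n$ and $s\le k\le\min(n/2,\,d+\lceil s\rceil)$,*
$$|\mathbb EJ_k[S_uf]-\mu_{S_uf}(\Sigma)|\le C\|B\|_*\,u^{-s}\,(C_1u\delta/k)^{k+1}.$$

*Proof.* Expand $\langle(S_uf)(\hat\Sigma_m),B\rangle$ about $\Sigma$ to order $k$. Lemma S2 removes the terms of orders $1,\dots,k$. By Lemma S4(i), what remains is at most
$$
C\,22^k\,\|B\|_*\,\frac{u^{k+1-s}}{(k+1)!}\ \max_{n/2\le m\le n}\mathbb E\|\hat\Sigma_m-\Sigma\|_{\rm op}^{k+1}.
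$$
Since $k+1\lesssim d\le n$, (A1) bounds the expectation by $(C\delta)^{k+1}$. Finally, $(k+1)!\ge(k/e)^{k+1}$. ∎

**Lemma S6.** *Let $q\ge d/4$ and $L_*\le n$. Let $\pi_0,\pi_1$ be probability measures on $[-1,1]$ with the same first $L_*$ moments. Draw $\theta\sim\pi_\iota$ and, independently, a uniform unit vector $o\in\mathbb R^q$. Let $Q_\iota$ be the marginal law of $n$ conditionally independent $\mathcal N(0,I_q+a\theta oo^\top)$ vectors. Then $\operatorname{TV}(Q_0,Q_1)\le(ed)^{-2}$.*

*Proof.* Take likelihood ratios with respect to $\mathcal N(0,I_q)^{\otimes n}$. A Gaussian integral shows that those at $(\theta,o)$ and $(\theta',o')$ have inner product
$$\{1-a^2\theta\theta'(o^\top o')^2\}^{-n/2}$$
in $L^2$ of that measure. Let $(x)_\ell$ denote the rising factorial, and let $\Delta_\ell=\int\theta^\ell\,d(\pi_1-\pi_0)$. The binomial series and the identity $\mathbb E(o^\top o')^{2\ell}=(1/2)_\ell/(q/2)_\ell$ give
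$$
4\operatorname{TV}(Q_0,Q_1)^2\le\sum_{\ell\ge0}\frac{(1/2)_\ell}{\ell!}\,\frac{(n/2)_\ell}{(q/2)_\ell}\,a^{2\ell}\Delta_\ell^2\le4\sum_{\ell>L_*}\ \prod_{i=0}^{\ell-1}\frac{a^2(n+2i)}{q+2i}.
$$
Every factor in the product is at most $a^2\max(1,4n/d)\le1/16$. The factors with $i<L_*\le n$ are also at most
$$12a^2n/d\le e^{-1}\min(1,n/d).$$
The sum is therefore at most $\{e\max(1,d/n)\}^{-L_*}\le(ed)^{-4}$. ∎

## S3 Auxiliary results

We use the following standard facts.

**(A1)** If $\|\Sigma\|_{\rm op}\le1$ and $\operatorname{tr}\Sigma\le d$, then for $q\ge1$ and an absolute constant $C$,
$$(\mathbb E\|\hat\Sigma_m-\Sigma\|_{\rm op}^q)^{1/q}\le C\big\{\sqrt{(d+q)/m}+(d+q)/m\big\}.$$
This is the integrated form of the tail bound of Koltchinskii and Lounici (2017).

**(A2)** For continuously differentiable $g$, the map $Dg(A)$ multiplies entries by the divided differences of $g$ in an eigenbasis of $A$ (Bhatia, 1997, Chapter V). It is therefore self-adjoint for the Frobenius inner product. Its norm is at most the maximum of $|g'|$ on the convex hull of the spectrum of $A$.

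**(A3)** An entire function $F$ of exponential type $\tau$ that is bounded on $\mathbb R$ satisfies $\sup_{\mathbb R}|F^{(k)}|\le\tau^k\sup_{\mathbb R}|F|$ (Boas, 1954, Chapter 11). In particular, a polynomial $p$ of degree at most $L$ satisfies $|p'(x)|\le L(1-x^2)^{-1/2}\max_{[-1,1]}|p|$ for $|x|<1$.

**(A4)** For $f\in\mathcal F_s$ and $u>0$, we have $\|S_uf\|_\infty\lesssim\min(1,u)$ and $\|f-S_uf\|_\infty\lesssim u^{-s}$. Moreover, $\|(S_uf)'\|_\infty\lesssim u^{1-s}$ if $s\le1$, and $\|f'-(S_uf)'\|_\infty\lesssim u^{1-s}$ if $s>1$. These follow from Taylor's formula, as $\mathsf K$ integrates to one and its higher moments vanish.

**(A5)** For $f\in\mathcal F_s$ and $L\ge1$, Jackson's theorem gives $E_L(f;[0,1])\lesssim L^{-s}$. A polynomial $p$ of degree at most $L$ has coefficients bounded by $C_2^L\max_{[0,1]}|p|$, with $C_2$ absolute (DeVore and Lorentz, 1993).

The last lemma is a classical result of Bernstein, for which we give a short proof.

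**Lemma S7.** *For every $s>0$ and $L\ge1$, we have $E_L(x_+^s;[-1,1])\ge cL^{-s}$.*

*Proof.* Each $E_L$ is positive. If the claim fails, there are polynomials $p_L$ of degree at most $L$, along a sequence $L\to\infty$, with uniform error $o(L^{-s})$. Let $k=\lceil s\rceil$ and
$$
F_L(y):=L^s\,p_L\big(\sin(y/L)\big)\Big\{\frac{\sin y}{L\sin(y/L)}\Big\}^k .
$$
This is a trigonometric polynomial in $y/L$ of degree at most $(k+1)L$, so it has exponential type at most $k+1$. The expression in braces is bounded in absolute value by $\min\{1,|L\sin(y/L)|^{-1}\}$. Hence $|F_L|\le2$ on $\mathbb R$ for large $L$.

By (A3), the derivatives of $F_L$ of each order are bounded uniformly in $L$, so any pointwise limit is infinitely differentiable. But $F_L(y)\to y_+^s(\sin y/y)^k$, which is not infinitely differentiable at zero. ∎
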